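# Linear-size spectral sparsifiers for hypergraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every weighted hypergraph on $n$ vertices has a $(1\pm\varepsilon)$ spectral sparsifier, for the energy of Louis's nonlinear Laplacian, with $O(n\varepsilon^{-2}\log(3/\varepsilon))$ hyperedges. The bound does not depend on the sizes or weights of the hyperedges. For fixed $\varepsilon$ it is linear in $n$, which is optimal; the best previous bound was $O(n\varepsilon^{-2}\log n)$. The same proof gives hypergraph cut sparsifiers of the optimal size $O(n/\varepsilon^2)$. In contrast, sums of squares of general seminorms can require $\Omega(n\log n)$ terms.

## 1. Introduction

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices, positive weights, and hyperedges of size between $2$ and $r$. For $x\in\mathbb R^V$ and $1\le p\le2$, put
$$\Delta_e(x)=\max_{u,v\in e}(x_u-x_v),\qquad Q_w(x)=\sum_{e\in E}w_e\,\Delta_e(x)^p .$$
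An *$\varepsilon$-sparsifier* is a vector $w'\in\mathbb R_{\ge0}^E$ such that
$$(1-\varepsilon)Q_w(x)\le Q_{w'}(x)\le(1+\varepsilon)Q_w(x)\qquad\text{for all }x\in\mathbb R^V.$$
Its *size* is its number of nonzero entries.

Louis [1] defined a hypergraph Laplacian by replacing each hyperedge, at a given vector $x$, with the single pair attaining $\Delta_e(x)$. Its energy is $Q_w$ with $p=2$, and sparsifiers for $p=2$ are called *spectral*. On indicator vectors $Q_w$ is the cut function, so a sparsifier for any $p$ preserves all cuts.

### Previous results

Graphs have spectral sparsifiers of size $O(n/\varepsilon^2)$, by Batson, Spielman and Srivastava [2]. For hypergraphs it has remained open whether size linear in $n$ is possible, even for fixed $\varepsilon$.

| Source | Size of spectral sparsifier |
|---|---|
| Soma–Yoshida [3] | $\tilde O(n^3/\varepsilon^2)$ |
| Bansal–Svensson–Trevisan [4] | $O(r^3n\log n/\varepsilon^2)$ |
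| Kapralov–Krauthgamer–Tardos–Yoshida [5] | $O(n\log^3n/\varepsilon^4)$ |
| Lee [6]; Jambulapati–Liu–Sidford [7] | $O(n\log n\log r/\varepsilon^2)$ |
| Preprint of July 2026 [8] | $O(n\log n/\varepsilon^2)$ |
| **This paper** | $O(n\log(3/\varepsilon)/\varepsilon^2)$ |

For cuts, Kogan and Krauthgamer [9] obtained $O(n(r+\log n)/\varepsilon^2)$, and Chen, Khanna and Nagda [10] obtained $O(n\log n/\varepsilon^2)$.

Logarithmic factors were recently removed for sums $\sum_i|\langle a_i,x\rangle|^p$, by Reis and Rothvoss [11] for $p=1$ and in [12, 13] for other exponents. There each summand involves one linear form. A hyperedge involves a maximum of many, so those theorems do not apply.

### New results

For $0<\varepsilon\le1$ let
$$\Lambda(\varepsilon)=\min\Big\{\frac1{2-p},\ \ln\frac3\varepsilon\Big\},\qquad\text{with }1/0=\infty .$$

**Theorem 1.** There is an absolute constant $C$ such that, for all $1\le p\le2$ and $0<\varepsilon<1$, every weighted hypergraph on $n$ vertices has an $\varepsilon$-sparsifier of size at most $Cn\varepsilon^{-2}\Lambda(\varepsilon)$. In particular, it has

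* a spectral sparsifier of size $O(n\varepsilon^{-2}\log(3/\varepsilon))$;
* a cut sparsifier of size $O(n/\varepsilon^2)$.

The cut bound matches the lower bound $\Omega(n/\varepsilon^2)$, which holds already for graphs when $\varepsilon>n^{-1/2}$ [14]. The spectral bound improves on [8] whenever $\log(1/\varepsilon)=o(\log n)$, and is asymptotically no worse for $\varepsilon\ge n^{-O(1)}$. We do not know whether its factor $\log(3/\varepsilon)$ is necessary. The theorem is an existence statement, and we claim no polynomial-time construction.

Hypergraph energies are special cases of sums of squared seminorms, studied in [15]. Linear size fails in that generality.

**Theorem 2.** For infinitely many $n$ there are seminorms $N_1,\dots,N_m$ on $\mathbb R^n$ such that every nonnegative reweighting approximating $\sum_iN_i^2$ within a factor $1\pm\frac14$ has $\Omega(n\log n)$ nonzero terms.

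### Method

We follow the partial-colouring approach to sparsification of Reis and Rothvoss [16, 11]. Section 2 reduces its volume hypothesis to a compression problem: for a distribution $\mu$ on $\mathbb R^V$, describe all the numbers $\mathbb E_\mu\Delta_e^p$ approximately with $O_\varepsilon(n)$ bits.

We draw a Poisson sample of rescaled vectors from $\mu$ and sketch it with $O(n)$ bits. The sketch estimates differences between *pairs* of vertices, and it supplies an error bound for each vertex. The decoder subtracts these bounds before maximising over the pairs in a hyperedge, so inaccurate vertices cannot inflate the maximum. Louis's idea of representing a hyperedge by its extremal pair gives the other direction: only those two vertices need to be accurate. No union bound over a hyperedge is taken, so $r$ never appears.

Several ingredients adapt known ideas: LePage series and precision sampling [17, 18], hashed sums [19], hierarchical nets for metric compression [20], the coupling of two resolutions in multilevel Monte Carlo [21], and U-statistics [22]. We prove what we need about them.

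**Conventions.** Fix $p\in[1,2]$. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants, independent of $p$. Since $\Lambda\ge1$,
$$\Lambda(\eta/t)\le\Lambda(\eta)+\ln t\le t\Lambda(\eta)\qquad(t\ge1).\tag{1}$$

## 2. From compression to sparsification

For a finitely supported probability measure $\mu$ on $\mathbb R^V$, write $a_e(\mu)=\mathbb E_\mu\Delta_e^p$. Sections 3–6 prove the following.

**Theorem 3.** Give each hyperedge a length $\ell_e\in\{2^i:i\in\mathbb Z\}$. Call $\mu$ *admissible* if $a_e(\mu)\le\ell_e^p$ for all $e$. For each $0<\eta\le1$ there is a finite set $\mathcal A\subset\mathbb R^E$, with $\ln|\mathcal A|\lesssim n\eta^{-2}\Lambda(\eta)$, such that every admissible $\mu$ has some $b\in\mathcal A$ with
$$\sum_ew_e|a_e(\mu)-b_e|\le\eta\sum_ew_e\ell_e^p .$$

To deduce Theorem 1 we use two published results.

**Reverse Santaló inequality** (Bourgain–Milman [23]). There is an absolute $c>0$ such that every origin-symmetric convex body $P\subset\mathbb R^m$ and its polar satisfy $\operatorname{vol}(P)\operatorname{vol}(P^\circ)\ge c^m/m!$.

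**Partial colouring** (Reis–Rothvoss [24, Theorem 9], in the form stated in [11, §2]). For every $c>0$ there is $C(c)$ with the following property. If $\mathcal K\subset[-1,1]^m$ is an origin-symmetric convex body of volume at least $c^m$, then some $s\in C(c)\mathcal K\cap[-1,1]^m$ has at least $m/2$ coordinates equal to $\pm1$.

**Lemma 4.** There is an absolute $C_1$ such that, if $0<\eta\le1$ and $m=|E|\ge n\eta^{-2}\Lambda(\eta)$, then $H$ has a $C_1\eta$-sparsifier of size at most $3m/4$.

*Proof.* Consider the bounded convex set
$$\mathcal C=\Big\{(w_ea_e(\mu))_{e\in E}:\ \sum_ew_ea_e(\mu)\le1\Big\},$$
which contains $0$. For $\mu$ as in this definition, let $\ell_e$ be the least power of two with $w_e\ell_e^p\ge\max\{w_ea_e(\mu),1/m\}$. Then $\mu$ is admissible for these lengths, and $\sum_ew_e\ell_e^p\le8$.

Write $\ell_e=2^{k_e}\ell_e^0$, where $\ell_e^0$ is the least power of two with $w_e(\ell_e^0)^p\ge1/m$. Then $k_e\ge0$ and $\sum_e2^{k_e}\le8m$, so $\sum_ek_e\le4m$. Hence at most $\binom{5m}m\le32^m$ length vectors occur. Applying Theorem 3 to each, we cover $\mathcal C$ by $e^{O(m)}$ closed $\ell_1$-balls of radius $8\eta$.

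Let $B_1^m$ be the unit $\ell_1$-ball, and put $P=\overline{\mathcal C-\mathcal C}+\eta B_1^m$. This body is covered by $e^{O(m)}$ such balls of radius $17\eta$, so $\operatorname{vol}(P)\le e^{O(m)}\eta^m/m!$. By the reverse Santaló inequality, $\mathcal K=\eta P^\circ$ has volume at least $e^{-O(m)}$. Also $\mathcal K\subset[-1,1]^m$, because $P\supset\eta B_1^m$.

Take a partial colouring $s\in C_1\mathcal K\cap[-1,1]^m$. Replacing $s$ by $-s$ if necessary, at least $m/4$ of its coordinates equal $-1$. If $Q_w(x)=1$, then $(w_e\Delta_e(x)^p)_e\in\mathcal C\subset P$. By homogeneity,
$$\Big|\sum_es_ew_e\Delta_e(x)^p\Big|\le C_1\eta\,Q_w(x)\qquad\text{for all }x,$$
the case $Q_w(x)=0$ being trivial. Set $w'_e=(1+s_e)w_e$. ∎

*Proof of Theorem 1.* We may assume $C_1\ge1$. Put $\eta_0=\varepsilon/(30C_1)$ and $m_0=n\eta_0^{-2}\Lambda(\eta_0)$. While the current size $m$ exceeds $m_0$, apply Lemma 4 with $\eta=\eta_0(m_0/m)^{1/4}$ and delete the hyperedges of weight zero. The hypothesis of the lemma holds by (1).

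Summing backwards from the last step, the values of $\eta$ total at most $\eta_0\sum_{i\ge0}(3/4)^{i/4}\le15\eta_0$. The accumulated factor therefore lies in $[1-\varepsilon/2,\,e^{\varepsilon/2}]\subset[1-\varepsilon,1+\varepsilon]$. The final size is at most $m_0\lesssim n\varepsilon^{-2}\Lambda(\varepsilon)$, again by (1). ∎

## 3. A sparse system of links

We now begin the proof of Theorem 3. The constructions in this section do not depend on $\mu$.

Form a multigraph by joining every pair of vertices in each $e$ by an edge of length $\ell_e$. Let $d$ be its shortest-path distance, possibly infinite, and let $F$ be a minimum spanning forest. For a function $\varphi$ on $\mathbb R^V$, write $\|\varphi\|=(\mathbb E_\mu|\varphi|^p)^{1/p}$. If $\mu$ is admissible, Minkowski's inequality gives
$$\|x_u-x_v\|\le d(u,v).\tag{2}$$

For a power of two $\ell$, let $F_\ell$ consist of the edges $f\in F$ of length $|f|\le\ell$. Put $\nu_\ell=\sum_{f\in F_\ell}(|f|/\ell)^{1/4}$. Summing a geometric series for each forest edge gives
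$$\sum_\ell\nu_\ell\le7n.\tag{3}$$

We treat each scale separately. **Until the final step of Section 6, fix $\ell$ and divide all lengths and vectors by $\ell$.** Write $\nu=\nu_\ell$. Call $e$ a *unit hyperedge* if now $\ell_e=1$. By minimality of $F$, each unit hyperedge lies in one tree of $F_\ell$.

**Roots.** In each tree of $F_\ell$, choose a maximal set of *roots* with pairwise tree distances greater than $1$. For each non-root $v$, choose a tree neighbour $v'$ on a shortest tree path from $v$ to the set of roots. Following these pointers leads to a root $v_1$ with $d(v,v_1)\le1$. Each forest edge is a pointer at most once. For a root $v$ put $v_1=v$, and for every vertex put $v_0=v$.

Let $\mathcal N_1$ be the set of roots in trees that have at least two roots. A closed walk around such a tree uses each edge twice and visits all its roots. Hence $|\mathcal N_1|\le2\nu$.

**Nets.** Put $A=10^{60}$ and $\operatorname{Ball}(o,t)=\{o'\in\mathcal N_1:d(o,o')\le t\}$. For $k\ge2$, let $\mathcal N_k$ be a maximal subset of
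$$\{o\in\mathcal N_1:\ |\operatorname{Ball}(o,10^k)|\ge A^{k-1}\}$$
with pairwise distances greater than $2\cdot10^k$.

Put $r_1=0$, and $r_k=10^k$ for $k\ge2$. For each $k\ge1$, the balls $\operatorname{Ball}(o,r_k)$ with $o\in\mathcal N_k$ are disjoint and have at least $A^{k-1}$ points each. So $|\mathcal N_k|\le A^{1-k}|\mathcal N_1|$, and $\mathcal N_k$ is eventually empty.

**Links.** Let $k\ge1$ and $o\in\mathcal N_k$.

* If some point of $\mathcal N_{k+1}$ is within distance $2\cdot10^{k+1}$ of $o$, choose one as the *level-$k$ parent* of $o$. Join $o$ to it by a *level-$k$ link*.
* Otherwise, join $o$ by level-$k$ links to all points of $\mathcal N_k$ within distance $5\cdot10^k$.

If $v_1\in\mathcal N_1$, let $v_{k+1}$ be the level-$k$ parent of $v_k$, for as long as this parent exists. From then on keep the sequence constant. If $v_1\notin\mathcal N_1$, put $v_k=v_1$ for all $k\ge1$.

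**Lemma 5.**

(a) There are at most $2A^{2-k}\nu$ level-$k$ links, each of length at most $20\cdot10^k$.

(b) If $u,v$ lie in a unit hyperedge, there is $K\ge1$ with two properties. For $1\le k<K$, both $u_ku_{k+1}$ and $v_kv_{k+1}$ are level-$k$ links. Also, either $u_K=v_K$ or $u_Kv_K$ is a level-$K$ link.

*Proof.* (a) Suppose $o\in\mathcal N_k$ has no level-$k$ parent. Maximality of $\mathcal N_{k+1}$ gives $|\operatorname{Ball}(o,10^{k+1})|<A^k$. This ball contains the disjoint balls $\operatorname{Ball}(o',r_k)$ for all $o'\in\mathcal N_k$ within distance $5\cdot10^k$ of $o$. So there are fewer than $A$ such points $o'$. Thus each point of $\mathcal N_k$ creates at most $A$ links.

(b) If $u_1=v_1$, take $K=1$. Otherwise $u_1,v_1\in\mathcal N_1$, since they lie in the same tree. Let $K$ be the first level at which $u_K$ or $v_K$ has no parent. Then
$$d(u_K,v_K)\le3+4\sum_{k=2}^K10^k\le5\cdot10^K,$$
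so these two points are equal or linked. ∎

## 4. Sketching a Poisson sample

Fix an admissible $\mu$. Put $B=10^{52}$ and $\delta_k=100^{-k}$.

A *sample* $\Pi$ is a collection of *items* $(X_j,\omega_j)$, where $X_j=\Gamma_j^{-1/p}x_j$. The $\Gamma_j$ are the points of a rate-one Poisson process on $(0,\infty)$. The $x_j$ have law $\mu$, and the *names* $\omega_j$ are uniform in $\{1,\dots,B\}^{\mathbb N}$. All these choices are independent.

A *bucket of depth $k$* is a word $\beta\in\{1,\dots,B\}^k$. We write $j\in\beta$ if $\omega_j$ begins with $\beta$. The *children* of $\beta$ are its one-letter extensions.

Let $\varphi,\varphi'\ge0$ be positively homogeneous of degree one. We use four facts.

* **(P1)** The number of items with $\varphi(X_j)\ge t$ is Poisson with mean $\|\varphi\|^p/t^p$.
* **(P2)** $\mathbb E\sum_j\varphi(X_j)^{1/2}\,\mathbf 1[\varphi(X_j)\ge1]\le2\|\varphi\|^p$.
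* **(P3)** Suppose $\|\varphi\|,\|\varphi'\|\le\rho$, with $\rho\ge1$. The expected number of items for which exactly one of $\varphi(X_j),\varphi'(X_j)$ is at least $t$ is at most $4\rho\|\varphi-\varphi'\|/t^p$.
* **(P4)** The union of two independent samples, with all vectors multiplied by $2^{-1/p}$, has the law of a sample.

Fact (P1) holds because its condition reads $\Gamma_j\le\varphi(x_j)^p/t^p$. Integrating gives (P2), with constant $p/(p-\frac12)\le2$. The expectation in (P3) equals $t^{-p}\,\mathbb E_\mu|\varphi^p-\varphi'^p|$, which Hölder's inequality bounds by $t^{-p}p(2\rho)^{p-1}\|\varphi-\varphi'\|$. Finally, doubling the points of a rate-two process gives a rate-one process, which proves (P4).

### Error bounds

For $k\ge0$, let $\varphi_{v,k}(x)$ be the maximum minus the minimum of $x$ on $\{v_0,\dots,v_{k+1}\}$. Summing (2) along this sequence gives $\|\varphi_{v,k}\|\le30\cdot10^k$. For a vertex $v$ and a unit hyperedge $e$, define
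$$I_k(v)=\{j:\varphi_{v,k}(X_j)\ge\delta_k\},\qquad I_k(e)=\{j:\Delta_e(X_j)\ge\delta_k\}.$$
These sets increase with $k$. By (P1), their sizes are Poisson with mean at most $900\cdot10^{6k}$.

Let $c$ be a vertex or a unit hyperedge. Call a level $k\ge1$ *bad for $c$* if $|I_k(c)|>10^{7k}$, or if two items of $I_k(c)$ share a bucket of depth $k$. Let $h(c)$ be the least $h\ge1$ such that no level $k\ge h$ is bad for $c$. Put
$$L(c)=57\cdot10^{7h(c)}.$$

Once a unit hyperedge $e$ is fixed, we call the items of $I_0(e)$ *heavy*. Their number $M$ is Poisson with mean $a_e(\mu)\le1$. Let $\mathcal H$ be the $\sigma$-field generated by the collection of heavy vectors, without their names.

**Lemma 6.** We have $\Pr(k\text{ is bad for }c)\lesssim10^{-40k}$. Moreover, for each fixed unit hyperedge,
$$\mathbb E[L(c)^4\mid\mathcal H]\lesssim(1+M)^{40}.$$

*Proof.* Given the vectors, two items share a bucket of depth $k$ with probability $B^{-k}$. By Markov's inequality and a union bound,
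$$\Pr(k\text{ is bad for }c)\le10^{-280k}\,\mathbb E|I_k(c)|^{40}+B^{-k}\,\mathbb E|I_k(c)|^2\lesssim10^{-40k}.$$

The non-heavy items form a Poisson process independent of $\mathcal H$, and all names remain independent and uniform given the vectors. So, conditionally on $\mathcal H$, the size $|I_k(c)|$ is at most $M$ plus a Poisson variable of mean at most $900\cdot10^{6k}$. The same calculation bounds the conditional probability of badness by $O((1+M)^{40}10^{-40k})$. Since $h(c)=k+1\ge2$ implies that $k$ is bad, multiplying by $10^{28(k+1)}$ and summing proves the second claim. ∎

### The sketch

Let $\operatorname{trunc}(z)$ denote $z$ rounded towards zero. For each vertex $v$, and for each level-$k$ link $oo'$ and bucket $\beta$ of depth $k$, define
$$s(v)=\sum_j\operatorname{trunc}\frac{X_j(v)-X_j(v_1)}3,\qquad s_k(o,o',\beta)=\sum_{j\in\beta}\operatorname{trunc}\frac{X_j(o)-X_j(o')}{3\delta_k}.$$
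Almost surely these sums have finitely many nonzero terms. Reversing a link changes the sign of $s_k$.

The *sketch* of $\Pi$ consists of all the integers $h(v)$, $s(v)$ and $s_k(o,o',\beta)$. It contains no data indexed by hyperedges.

**Lemma 7.** There is a probability mass function $\pi$, independent of $\mu$, such that
$$\mathbb E\ln\frac1{\pi(\text{sketch})}\lesssim\nu .$$

*Proof.* For $\alpha>0$, define a mass function on $\mathbb Z$ by
$$\pi_\alpha(0)=\frac1{1+\alpha},\qquad\pi_\alpha(z)=\frac\alpha{1+\alpha}\cdot\frac1{2|z|(|z|+1)}\quad(z\ne0).$$
Since $\ln(1+t)\le\sqrt t$, we have $\ln(1/\pi_\alpha(z))\le\alpha^{-1/2}+3|z|^{1/2}$ for $z\ne0$. So an integer random variable $\xi$ with $\mathbb E|\xi|^{1/2}\le\alpha$ has *cost*
$$\mathbb E\ln(1/\pi_\alpha(\xi))\le4\alpha+\sqrt\alpha.\tag{4}$$
We describe the sketch by a list of integers, each with a bound $\alpha$ independent of $\mu$. We then take the product of the corresponding mass functions. Costs add, whether or not the integers are independent.

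*Links.* By (2), (P2) and subadditivity of the square root, $\mathbb E|s_k(o,o',\beta)|^{1/2}\lesssim10^{6k}$. By Lemma 5(a), the total cost is
$$\lesssim\nu\sum_{k\ge1}A^{2-k}B^k10^{6k}\lesssim\nu .$$

*Roots.* Every root has $s(v)=0$. A root outside $\mathcal N_1$ has all $I_k(v)$ empty, so $h(v)=1$. A root in $\mathcal N_1$ has $\mathbb Eh(v)\lesssim1$ by Lemma 6. The total cost is $\lesssim|\mathcal N_1|\le2\nu$.

*Non-roots.* Let the pointer $vv'$ have length $\lambda\le1$. We record $h(v)-h(v')$ and $s(v)-s(v')$.

The sequences of $v$ and $v'$ agree from index $1$ on, so $\|\varphi_{v,k}-\varphi_{v',k}\|\le\lambda$. By (P3), $\Pr(I_k(v)\ne I_k(v'))\lesssim\lambda10^{5k}$. Together with Lemma 6, this shows that level $k$ is bad for exactly one of $v,v'$ with probability
$$\lesssim\min\{\lambda10^{5k},10^{-40k}\}\le\sqrt\lambda\,10^{-17k}.$$
The difference $|h(v)-h(v')|$ is at most the sum of all such levels $k$. Hence $\mathbb E|h(v)-h(v')|^{1/2}\lesssim\sqrt\lambda$.

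Next put $z_j=(X_j(v)-X_j(v_1))/3$ and $z'_j=(X_j(v')-X_j(v_1))/3$. If their truncations differ, one of two things happens:

* $\max(|z_j|,|z'_j|)\ge\lambda^{-1/2}$; or
* for some sign $\sigma$ and integer $1\le i\le\lambda^{-1/2}$, exactly one of $\sigma z_j,\sigma z'_j$ is at least $i$.

By (P1), and (P3) applied to positive parts, the expected number of such items is $\lesssim\sqrt\lambda$. If $|z_j-z'_j|<1$, the truncations differ by at most $1$. Otherwise they differ by at most $2|z_j-z'_j|$, and (P2) applies. Therefore
$$\mathbb E|s(v)-s(v')|^{1/2}\lesssim\sqrt\lambda+\lambda^p\lesssim\sqrt\lambda .$$

By (4), the pointer costs $O(\lambda^{1/4})$. These costs sum to $O(\nu)$. ∎

## 5. Decoding

Fix a unit hyperedge $e$, and let
$$Y=\sum_{j\in I_0(e)}X_j$$
be the sum of its heavy vectors.

**Lemma 8.** For each $u,v\in e$ there is a function $R(u,v)$ of the sketch, defined without reference to $\mu$, such that almost surely
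$$|R(u,v)-(Y(u)-Y(v))|\le L(u)+L(v)+L(e).$$

*Proof.* Take $K$ from Lemma 5(b). Put $D_j^k=X_j(u_k)-X_j(v_k)$ for $0\le k\le K$, and $D_j^k=0$ for $k>K$. Write $[z]_k=3\delta_k\operatorname{trunc}(z/(3\delta_k))$, and set
$$y_j^k=\begin{cases}[X_j(u_k)-X_j(u_{k+1})]_k-[X_j(v_k)-X_j(v_{k+1})]_k,&k<K,\\ [X_j(u_K)-X_j(v_K)]_K,&k=K,\\ 0,&k>K.\end{cases}$$
By Lemma 5(b), the sketch determines $S_k(\beta)=\sum_{j\in\beta}y_j^k$ for every bucket $\beta$ of depth $k$. At depth zero this sum is $3(s(u)-s(v))$.

Let $\tau_k(z)=z$ if $|z|>10\delta_k$, and $\tau_k(z)=0$ otherwise. Put $R_k\equiv0$ for $k>K$, and recursively define
$$R_k(\beta)=S_k(\beta)+\sum_{\beta'\text{ child of }\beta}\tau_k(R_{k+1}(\beta')).$$
The output $R(u,v)$ is the value of $R_0$ at the empty word.

For the analysis, put $I_k=I_k(u)\cup I_k(v)\cup I_k(e)$. For all $j$ and $k$,
$$|y_j^k-(D_j^k-D_j^{k+1})|\le6\delta_k.\tag{5}$$
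If $j\notin I_k$, the triangle inequality through $u$ and $v$ gives $|D_j^k|,|D_j^{k+1}|<3\delta_k$. The differences along $u_ku_{k+1}$ and $v_kv_{k+1}$ are then also less than $\delta_k$ in absolute value. Hence
$$j\notin I_k\quad\Longrightarrow\quad y_j^k=0\ \text{ and }\ |D_j^{k+1}|\le3\delta_k.\tag{6}$$

Let $h=\max\{h(u),h(v),h(e)\}$, which is almost surely finite. For $k\ge h$, each bucket of depth $k$ contains at most three items of $I_k$.

*Levels $k\ge h$.* We show by downward induction that
$$\Big|R_k(\beta)-\sum_{j\in\beta\cap I_k}D_j^k\Big|\le100\delta_k.\tag{7}$$
This is trivial for $k>K$. Assume it at level $k+1$, and let $\beta'$ be a child of $\beta$. This child contains at most three items of $I_{k+1}$. By (6),
$$\Big|R_{k+1}(\beta')-\sum_{j\in\beta'\cap I_k}D_j^{k+1}\Big|\le100\delta_{k+1}+9\delta_k=10\delta_k.$$
So a child that misses $I_k$ contributes zero after applying $\tau_k$. At most three children meet $I_k$, and each has error at most $20\delta_k$ after applying $\tau_k$. By (5) and (6), $S_k(\beta)$ is within $18\delta_k$ of $\sum_{j\in\beta\cap I_k}(D_j^k-D_j^{k+1})$. The total error is at most $78\delta_k$, which proves (7).

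*Levels $k<h$.* Put $I=I_h$. By (7), a bucket of depth $h$ that misses $I$ has $|R_h|\le\delta_{h-1}$, so it contributes zero to its parent. By (6) and downward induction, every shallower bucket that misses $I$ has $R_k=0$.

For $k\le h$, define
$$\mathrm{err}_k=\sum_{\beta}\Big|R_k(\beta)-\sum_{j\in\beta\cap I}D_j^k\Big|,$$
where the outer sum is over the buckets of depth $k$ that meet $I$. There are at most $|I|$ of them, so $\mathrm{err}_h\le100\delta_h|I|\le|I|$. The map $\tau_k$ changes a number by at most $10\delta_k$. With (5) and (6), this gives
$$\mathrm{err}_k\le\mathrm{err}_{k+1}+16\delta_k|I|\qquad(k<h).$$
Therefore $|R(u,v)-\sum_{j\in I}D_j^0|\le18|I|$.

The set $I$ contains all heavy items, and its other items satisfy $|D_j^0|<1$. Since level $h$ is not bad for any of $u,v,e$,
$$|R(u,v)-(Y(u)-Y(v))|\le19|I|\le57\cdot10^{7h}\le L(u)+L(v)+L(e).\qquad∎$$

We will decode either one sample or two independent samples together. For two samples, let each of $R,L,Y,M$ be the sum of its two values, and let $\mathcal H$ be generated by both collections of heavy vectors. In either case define
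$$Z=\Delta_e(Y),\qquad\widehat Z=\max_{u,v\in e}\big(R(u,v)-L(u)-L(v)\big)_+ .$$
The sketches determine $\widehat Z$.

**Lemma 9.** $\mathbb E[(1+|\widehat Z-Z|)^4\mid\mathcal H]\lesssim(1+M)^{40}$.

*Proof.* Lemma 8 gives $\widehat Z\le Z+L(e)$. Let $(u^*,v^*)$ be an extremal pair of $e$ for $Y$, with ties broken by a fixed order. Using only this pair gives
$$\widehat Z\ge Z-L(e)-2L(u^*)-2L(v^*).$$
The pair is $\mathcal H$-measurable, so the conditional bound of Lemma 6 applies to both of its vertices. ∎

## 6. Estimating the energies

Continue with a unit hyperedge $e$, and put $a=a_e(\mu)\le1$. Set
$$\Lambda=\Lambda(\eta),\qquad T=(3/\eta)^{10},\qquad g(z)=\min(z,T)^p .$$

Let $\Pi_1,\Pi_2$ be independent samples, and let $\Pi_0$ be their rescaled union from (P4). Subscripts $0,1,2$ refer to decoding these three samples separately. The subscript $12$ refers to decoding $\Pi_1$ and $\Pi_2$ together. Define
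$$U=g(\widehat Z_1)+g(\widehat Z_2)-g(\widehat Z_{12}),\qquad W=g(\widehat Z_{12})-g(2^{1/p}\widehat Z_0).$$
Computing $U$ requires only the sketches of $\Pi_1$ and $\Pi_2$. Computing $W$ also requires the sketch of $\Pi_0$.

**Lemma 10.** $\mathbb E(U+W)=2a\ln2+O(\eta)$.

*Proof.* We first show that, for one sample,
$$\Pr(\widehat Z>t)=at^{-p}+O(t^{-p-0.1})\qquad(t\ge\tfrac12).\tag{8}$$
By adjusting the constant, we may assume $t\ge4^{10}$. Let $J$ be the largest value of $\Delta_e$ on a heavy item, with $J=0$ if there is none. By (P1), for $z\ge1$,
$$\Pr(J>z)=1-e^{-az^{-p}}=az^{-p}+O(z^{-2p}).$$
Consider three events.

* At least two items have $\Delta_e(X_j)\ge t^{0.8}$. This has probability $O(t^{-1.6p})$.
* $M>t^{0.1}$. This has probability $O(t^{-3})$.
* $|\widehat Z-Z|>t^{0.9}$. By Lemma 9, this has probability $O(t^{-3.6})$.

Outside these events, the triangle inequality for $\Delta_e$ gives $|Z-J|\le t^{0.9}$, and so $|\widehat Z-J|\le2t^{0.9}$. Comparing with $\Pr(J>t\pm2t^{0.9})$ proves (8).

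By (P4), the variables $\widehat Z_0,\widehat Z_1,\widehat Z_2$ have the same law. Also $g(2^{1/p}z)=2\min(z,2^{-1/p}T)^p$. Hence
$$\mathbb E(U+W)=2\int_{2^{-1/p}T}^Tp\,t^{p-1}\Pr(\widehat Z>t)\,dt=2a\ln2+O(T^{-0.1}).\qquad∎$$

**Lemma 11.** We have
$$\mathbb EW^2\lesssim\Lambda,\qquad\mathbb E\big[\mathbb E(U\mid\Pi_i)^2\big]\lesssim\Lambda\quad(i=1,2),\qquad\mathbb EU^2\lesssim\ln^2T.$$

*Proof. A moment bound.* Consider one or two samples. Then $M$ is Poisson with mean at most $2$. Given $M$, the values $\zeta_1,\dots,\zeta_M$ of $\Delta_e$ on the heavy items, in random order, are independent with $\Pr(\zeta_i>t)=t^{-p}$ for $t\ge1$. Since $Z\le\sum_i\zeta_i$, for $0\le\gamma\le2$ we have
$$(1+\min(Z,T))^\gamma\le(1+M)^2\Big(1+\sum_i\min(\zeta_i,T)^\gamma\Big).$$
Consequently
$$\mathbb E\big[(1+M)^{40}(1+\min(Z,T))^\gamma\big]\lesssim1+\int_1^Tt^{\gamma-p-1}\,dt.\tag{9}$$
For $\gamma=2p-2$, the right side is $O(\Lambda)$.

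*Removing the decoding error.* For $z,z'\ge0$, the mean value theorem gives
$$|g(z')-g(z)|\le2(1+|z'-z|)^2(1+\min(z,T))^{p-1}.\tag{10}$$
Square this inequality, condition on $\mathcal H$, and apply Lemma 9 and (9). It follows that each of
$$g(\widehat Z_1)-g(Z_1),\quad g(\widehat Z_2)-g(Z_2),\quad g(\widehat Z_{12})-g(Z_{12}),\quad g(2^{1/p}\widehat Z_0)-g(2^{1/p}Z_0)$$
has second moment $O(\Lambda)$.

The vector $2^{1/p}Y_0$ is obtained from $Y_1+Y_2$ by omitting the items with $1\le\Delta_e(X_j)<2^{1/p}$. Thus $|2^{1/p}Z_0-Z_{12}|\le2(M_1+M_2)$. By (9) and (10), $g(2^{1/p}Z_0)-g(Z_{12})$ also has second moment $O(\Lambda)$.

These bounds prove $\mathbb EW^2\lesssim\Lambda$. They also give $\mathbb E(U-\kappa)^2\lesssim\Lambda$, where
$$\kappa=g(Z_1)+g(Z_2)-g(Z_{12}).$$

*Bounding $\kappa$.* Put $z_i=\min(Z_i,T)$. If $Z_1\ge Z_2$, then $|Z_{12}-Z_1|\le Z_2$, so $|\min(Z_{12},T)-z_1|\le z_2$. This gives $|\kappa|\le5z_2z_1^{p-1}$. Combining it with the symmetric case, we always have
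$$|\kappa|\le5z_1^\theta z_2^{p-\theta}\qquad\text{for every }\theta\in[p-1,1].$$

Take $\theta=\max\{p-1,\frac14\}$. By (9), $\mathbb Ez_2^{p-\theta}\lesssim1$ and $\mathbb Ez_1^{2\theta}\lesssim\Lambda$. Independence gives $\mathbb E[\mathbb E(\kappa\mid\Pi_1)^2]\lesssim\Lambda$, and the same holds for $\Pi_2$ by symmetry.

Taking $\theta=p/2$ instead gives $\mathbb E\kappa^2\lesssim(\mathbb Ez_1^p)^2\lesssim\ln^2T$. Since $\mathbb E(U-\kappa)^2\lesssim\Lambda\le\ln T$, both claims about $U$ follow. ∎

*Proof of Theorem 3.* Put $N=\lceil\Lambda\eta^{-2}\rceil$. Draw independent samples $\Pi_1^1,\dots,\Pi_1^N$ and $\Pi_2^1,\dots,\Pi_2^N$. Record their sketches, together with the sketch of the rescaled union of $\Pi_1^i$ and $\Pi_2^i$ for each $i$. From these $3N$ sketches compute, for every unit hyperedge,
$$b_e=\frac1{2\ln2}\Big(\frac1{N^2}\sum_{i,j}U(\Pi_1^i,\Pi_2^j)+\frac1N\sum_iW(\Pi_1^i,\Pi_2^i)\Big).$$

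In the double sum, terms with different $i$ and different $j$ are independent. Two terms sharing exactly one sample have covariance equal to the variance of the conditional expectation of $U$ given that sample. The terms of the second sum are independent. Lemma 11 therefore gives
$$\operatorname{Var}(b_e)\lesssim\frac\Lambda N+\frac{\ln^2T}{N^2}\lesssim\eta^2.$$
With Lemma 10, this yields $\mathbb E|b_e-a_e(\mu)|\lesssim\eta$.

Now do this at every scale that occurs among the $\ell_e$, and undo the normalisations. Call the list of all sketches the *message*. The vector $b$ is a function of the message that does not depend on $\mu$, and
$$\mathbb E\sum_ew_e|b_e-a_e(\mu)|\lesssim\eta\sum_ew_e\ell_e^p .$$
Let $\pi^*$ be the product of the mass functions from Lemma 7. It too is independent of $\mu$. By (3),
$$\mathbb E\ln\frac1{\pi^*(\text{message})}\lesssim N\sum_\ell\nu_\ell\lesssim Nn.$$

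By Markov's inequality, some message satisfies both bounds with their constants tripled. For any $t$, at most $e^t$ messages have $\ln(1/\pi^*)\le t$. Let $\mathcal A$ consist of the vectors decoded from the messages with $\ln(1/\pi^*)\le CNn$, for a sufficiently large absolute constant $C$.

This proves the theorem with error $O(\eta)$ in place of $\eta$. Dividing $\eta$ by an absolute constant and using (1) finishes the proof. ∎

The proof of Theorem 1 is now complete.

## 7. General seminorms: proof of Theorem 2

Let $q$ be a large prime, and work in $\mathbb R^{\mathbb F_q^2}\oplus\mathbb R$, of dimension $n=q^2+1$. For each of the $q^3$ polynomials $P$ over $\mathbb F_q$ of degree at most two, let $u_P$ be $q^{-1/2}$ times the indicator of its graph. These are unit vectors, and $|\langle u_P,u_{P'}\rangle|\le2/q$ for $P\ne P'$.

Choose $m=q^3$ random sets $\mathcal S_1,\dots,\mathcal S_m$ of polynomials, including each polynomial in each set independently with probability $16/q^2$. Put $k=\lfloor q^2\ln q/64\rfloor$. With probability tending to one, both of the following hold.

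1. *Every polynomial lies in at least $12q$ of the sets.* The mean is $16q$, so this follows from the Chernoff bound and a union bound.
2. *No $k$ of the sets cover all polynomials.* For $k$ fixed sets, each polynomial is independently uncovered with probability $(1-16/q^2)^k\ge q^{-1/2}$. So these sets form a cover with probability at most $\exp(-q^{5/2})$. There are at most $m^k=\exp(O(q^2\ln^2q))$ choices.

Fix such sets, and define the seminorms
$$N_i(x,t)=\max\Big\{|t|,\ \max_{P\in\mathcal S_i}|\langle u_P,x\rangle|\Big\},$$
where an empty maximum is zero.

Suppose nonnegative weights $w'$, with at most $k$ nonzero entries, give a $(1\pm\frac14)$-approximation of $\sum_iN_i^2$. Testing at $(0,1)$ shows that $\sum_iw'_i\le5m/4$. By property 2, some polynomial $P$ lies in no set of positive weight. Then
$$\sum_iw'_iN_i(u_P,0)^2\le\frac{5m}4\cdot\frac4{q^2}=5q.$$
By property 1, the left side must be at least $\frac34\cdot12q=9q$. This is a contradiction, so more than $k=\Omega(n\log n)$ terms are needed. ∎
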